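\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ASL}{\operatorname{ASL}}
\DeclareMathOperator*{\avg}{avg}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mydef}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}

\title[Invariant random subsets]{Invariant random subsets for unipotently generated affine groups}
\author{Claude}
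\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
De Finetti's theorem describes the random subsets of a countable set that are invariant under all permutations. Fr\k{a}czyk and Machado studied the random subsets of $\bZ^d$ that are invariant under $\ASL_d(\bZ)$, using property (T) and superrigidity for $d\geq 3$, and left the case $d=2$ open. We classify the $(\Gamma\ltimes\bZ^d)$-invariant random subsets for every $d\geq2$ and every $\Gamma\leq\SL_d(\bZ)$ that is generated by finitely many unipotents and is irreducible over $\bQ$, thin groups included. The ergodic ones arise by drawing a polynomial sequence in a product of nilmanifolds from an algebraic measure and then keeping points independently. Irreducibility is necessary, and the nilmanifolds cannot be replaced by tori. As a consequence, a random subset that is invariant under translations and under $\Gamma$ is invariant under the whole congruence closure of $\Gamma$.
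\end{abstract}

\maketitle

\section{Introduction}

In the 1930s de Finetti proved that a random subset of a countably infinite set whose law is invariant under all permutations is a mixture of \textit{Bernoulli} sets, in which points are kept independently with a fixed probability. At the other extreme, the translation-invariant random subsets of $\bZ^d$ admit no reasonable classification. Fr\k{a}czyk--Machado \cite{FM} recently considered the intermediate group $\ASL_d(\bZ)=\SL_d(\bZ)\ltimes\bZ^d$, as a discrete model for Marklof's problem on affine-invariant point processes \cite{Ad}. We study the same question for subgroups.

\begin{mydef}
Let $\Gamma\leq\SL_d(\bZ)$ and let $G=\Gamma\ltimes\bZ^d$ act on $\bZ^d$ by affine maps. A random set $E\subset\bZ^d$ is \textit{$G$-invariant} if its law is a $G$-invariant measure on $\{0,1\}^{\bZ^d}$, and \textit{ergodic} if this measure is $G$-ergodic. The \textit{sample} of a random family $(p_v)\in[0,1]^{\bZ^d}$ is the random set obtained by drawing $(p_v)$ and then keeping each $v$ independently with probability $p_v$.
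\end{mydef}

In the weakly mixing case there is an exact analogue of de Finetti's theorem.

\begin{thm}[Fr\k{a}czyk--Machado, Corollary 1.3 in \cite{FM}]
Let $d\geq3$. An $\ASL_d(\bZ)$-invariant random subset of $\bZ^d$ that is weakly mixing under translations is Bernoulli.
\end{thm}

The main theorem of \cite{FM} asserts that, for $d\geq3$, every $\ASL_d(\bZ)$-invariant random subset can be approximated by samples of functions of random torus-valued polynomials. The argument uses property (T) and superrigidity, and the classification for $d=2$ is left open. We solve this problem, together with the corresponding problem for many groups of infinite index in $\SL_d(\bZ)$. The answer involves polynomials with values in nilmanifolds.

\begin{mydef}
A \textit{filtered nilmanifold} is a quotient $Y=N/\Lambda$ of a connected, simply connected nilpotent Lie group by a lattice, together with rational subspaces $\operatorname{Lie}(N)=\fn_0\supset\fn_1\supset\cdots$ that are eventually zero and satisfy $[\fn_i,\fn_j]\subset\fn_{i+j}$. We write $P$ for the group of maps $g:\bR^d\to N$ such that $\log g$ is a polynomial whose homogeneous part of degree $k$ takes values in $\fn_k$ for each $k$. We put
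$$\Delta=\{g\in P~|~g(\bZ^d)\subset\Lambda\},\qquad X(Y)=P/\Delta.$$
\end{mydef}

The space $X(Y)$ is itself a compact nilmanifold (see Section~\ref{sec:measures}). We identify $g\Delta$ with the sequence $\varphi(v)=g(v)\Lambda$, $v\in\bZ^d$. Integer affine maps act on $X(Y)$ by $(\gamma\varphi)(v)=\varphi(\gamma^{-1}v)$. Note that $X(Y\times Y')=X(Y)\times X(Y')$.

\begin{mydef}
A $G$-invariant probability measure on $X(Y)$ is \textit{algebraic} if it is the average of the Haar measures on finitely many closed orbits of a closed connected subgroup of $P$.
\end{mydef}

Our main result gives the classification and determines the unipotently generated groups for which it holds.

\begin{thm}\label{thm:main}
Let $d\geq2$, let $\Gamma\leq\SL_d(\bZ)$ be generated by finitely many unipotent elements and let $G=\Gamma\ltimes\bZ^d$. The following are equivalent.
\begin{enumerate}
\item The action of $\Gamma$ on $\bQ^d$ is irreducible.
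\item For every ergodic $G$-invariant random set $E\subset\bZ^d$ there are filtered nilmanifolds $Y_1,Y_2,\ldots$, a Borel function $F:\prod_jY_j\to[0,1]$ and a random $\varphi=(\varphi_j)\in\prod_jX(Y_j)$ such that the law of $(\varphi_1,\ldots,\varphi_j)$ is ergodic and algebraic for every $j$, and $E$ has the same law as the sample of $(F(\varphi(v)))_v$.
\item Every $G$-invariant random subset of $\bZ^d$ that is weakly mixing under translations is Bernoulli.
\end{enumerate}
\end{thm}

\begin{remark}\label{rem:approx}
Every sample as in (2) is $G$-invariant, so under (1) the $G$-invariant random sets are exactly the mixtures of such samples. Condition (2) also gives approximation in the sense of \cite{FM}. Given $\epsilon>0$, choose a continuous $F'$ with values in $[0,1]$, depending on finitely many coordinates, with $\bE|F(\varphi(0))-F'(\varphi(0))|\leq\epsilon$. Let $U_v$ be independent and uniform in $[0,1]$. Then
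$$E=\{v~|~U_v<F(\varphi(v))\},\qquad E'=\{v~|~U_v<F'(\varphi(v))\}$$
is a $G$-invariant coupling with $\bP(0\in E\triangle E')\leq\epsilon$.
\end{remark}

For Zariski dense groups the algebraic measures can be written down. The case $\Gamma=\SL_2(\bZ)$ of the next theorem settles the problem left open in \cite{FM}. We write $G_q$ for the image of $G$ in the affine group of $(\bZ/q\bZ)^d$.

\begin{thm}\label{thm:dense}
Let $d\geq 2$ and let $\Gamma\leq\SL_d(\bZ)$ be Zariski dense in $\SL_d$ and generated by finitely many unipotents. Let $E$ be an ergodic $G$-invariant random set and let $\epsilon>0$. Then there are a filtered nilmanifold $Y$, an integer $q\geq1$ and a continuous $F:(\bZ/q\bZ)^d\times Y\to[0,1]$ with the following property. If $\varphi\in X(Y)$ is Haar random, $\sigma\in G_q$ is uniform and independent of $\varphi$, and $E'$ is the sample of $(F(\sigma v,\varphi(v)))_v$, then $E$ and $E'$ have a $G$-invariant coupling with $\bP(0\in E\triangle E')\leq\epsilon$.
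\end{thm}

Tori do not suffice in any dimension. In particular, the family of models in \cite[Theorem 1.2]{FM} has to be enlarged even when $d\geq3$.

\begin{prop}\label{prop:heis}
For every $d\geq2$ there are an $\ASL_d(\bZ)$-invariant random set $E$ and a constant $c>0$ with the following property. Let $\Theta:\bZ^d\to\bT^k$ be a random polynomial with translation-invariant law, let $f:\bT^k\to[0,1]$ be Borel and let $E'$ be the sample of $(f(\Theta(v)))_v$. Then $\bP(0\in E\triangle E')\geq c$ in every translation-invariant coupling.
\end{prop}

The classification also shows that invariant random sets cannot distinguish $\Gamma$ from its \textit{congruence closure}
$$\overline\Gamma=\{\gamma\in\SL_d(\bZ)~|~\text{for every }q\geq 1\text{, }\gamma\text{ is congruent modulo }q\text{ to an element of }\Gamma\}.$$

\begin{thm}\label{thm:congruence}
If $\Gamma$ satisfies the hypotheses and condition (1) of Theorem~\ref{thm:main}, then every $(\Gamma\ltimes\bZ^d)$-invariant random subset of $\bZ^d$ is $(\overline\Gamma\ltimes\bZ^d)$-invariant.
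\end{thm}

\begin{corol}\label{cor:thin}
Let $\Gamma\leq\SL_d(\bZ)$ be any Zariski dense subgroup that contains a unipotent $u\neq1$. Then there is a finite index subgroup of $\SL_d(\bZ)$ under which every $(\Gamma\ltimes\bZ^d)$-invariant random set is invariant.
\end{corol}

\begin{proof}
The $\Gamma$-conjugates of $u$ generate a group whose Zariski closure is infinite and normal in $\SL_d$, hence equal to $\SL_d$. Groups generated by unipotents have connected Zariski closure, so by dimension finitely many conjugates generate a Zariski dense subgroup $\Gamma_0$. By strong approximation \cite{No,We}, the closure of $\Gamma_0$ in $\SL_d(\widehat\bZ)$ is open, so $\overline{\Gamma_0}$ has finite index. Apply Theorem~\ref{thm:congruence} to $\Gamma_0$.
\end{proof}

For example, all of these results apply to the free group generated by $\left(\begin{smallmatrix}1&3\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\3&1\end{smallmatrix}\right)$, which has infinite index in $\SL_2(\bZ)$. Theorems~\ref{thm:main} and~\ref{thm:congruence} also apply to $\operatorname{Sp}_{2n}(\bZ)$ and to the adjoint action of $\SL_n(\bZ)$ on $\mathfrak{sl}_n(\bZ)$. In the last case new algebraic measures appear, such as the law of $v\mapsto\theta\operatorname{tr}(v^2)+\alpha(v)$ modulo $1$, where $\theta$ is a fixed irrational and $\alpha$ is a Haar random affine map to $\bT$. Our methods do not apply to groups without unipotent elements.

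The idea behind the proof is due to Bulinski--Fish \cite{BF}. In their work on the Glasner property they replaced random walks on a unipotently generated group by a polynomial sequence inside the group, whose orbits flee every hyperplane and can be analysed by Weyl's theorem. We use such sequences twice. In Section~\ref{sec:indep} they show that the points of $E$ are independent over the Host--Kra factors. For $\ASL_d(\bZ)$ this reduction, including the use of the concatenation theorems of Tao--Ziegler \cite{TZ}, is due to \cite{FM}, and Frantzikinakis \cite{Fr} made a similar reduction for dilation-invariant processes. The Host--Kra structure theorem then provides approximating nilsequences, but it does not provide them equivariantly. This is the point where \cite{FM} needs property (T). We instead make arbitrary choices and average them along the polynomial sequences. Although $G$ is not amenable, these averages converge to invariant measures on every $X(Y)$.

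We note that Candela--Szegedy \cite{CS} obtained a related representation, by nilspaces, for cubic exchangeable processes. The algebraicity of ergodic measures on a fixed $X(Y)$ is an instance of the theory of Ratner \cite{Ra} and Shah \cite{Sh}, and we borrow from that theory the description of an orbit closure by a smallest rational subgroup. We do not use their theorems, or those of \cite{FM}.

\section{Hyperplane-fleeing orbits and conditional independence}\label{sec:indep}

We first dispose of the two easier implications.

\begin{proof}[Proof of $(2)\implies(3)\implies(1)$ in Theorem~\ref{thm:main}]
Assume (2), and let $E$ be weakly mixing under translations. Then $E$ is ergodic, so it is the sample of some $(F(\varphi(v)))_v$. Translations act on each $X(Y_j)$ by commuting unipotent automorphisms, so they act distally on $\prod_jX(Y_j)$. Distal systems are disjoint from weakly mixing ones \cite{Fu,Gl}, so $E$ is independent of $\varphi$. Hence $F(\varphi(v))=\bP(v\in E\,|\,\varphi)$ is constant and $E$ is Bernoulli.

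If (1) fails, let $W$ be a proper non-zero invariant subspace of $\bQ^d$. Keep each coset of $W\cap\bZ^d$ independently with probability $1/2$. The union of the kept cosets is $G$-invariant and is not Bernoulli. It is weakly mixing under translations because there are infinitely many cosets.
\end{proof}

Given unipotent integer matrices $u_1,\ldots,u_m$, extend the indices periodically and put
\begin{equation}\label{eq:A}
A_L(n)=u_1^{n_1}u_2^{n_2}\cdots u_{Lm}^{n_{Lm}},\qquad n\in\bZ^{Lm}.
\end{equation}
The entries of $A_L$ are polynomials with rational coefficients, and $A_L(0)=1$. The next two lemmas adapt the construction in \cite[Section 3]{BF}.

\begin{lemma}\label{lem:dense}
For all large $L$, the image of $A_L$ has the same Zariski closure as $\langle u_1,\ldots,u_m\rangle$.
\end{lemma}

\begin{proof}
The Zariski closures $V_L$ of the images are irreducible and increase with $L$, so by dimension they are eventually equal to some $V$. Since $V_Lu_i^{\pm1}\subset V_{L+1}$, the set $V$ is stable under right multiplication by the group. As $1\in V$, it contains the group.
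\end{proof}

For the rest of this section, $d\geq2$ and $\Gamma=\langle u_1,\ldots,u_m\rangle$ is irreducible on $\bQ^d$. We fix $A=A_L$ as in Lemma~\ref{lem:dense}.

\begin{lemma}\label{lem:flee}
If $w\in\bZ^d\setminus\{0\}$ and $\ell$ is a non-zero rational linear form, then the polynomial $\ell(A(n)w)$ is non-constant. Consequently, given non-zero $w_1,\ldots,w_s\in\bZ^d$, there are $\gamma_1,\gamma_2,\ldots\in\Gamma$ such that, for each $j$, any $d$ terms of the sequence $(\gamma_iw_j)_i$ are linearly independent.
\end{lemma}

\begin{proof}
If the polynomial is constant, then $\ell$ is constant on $\Gamma w$ by Lemma~\ref{lem:dense}. The span of $\Gamma w-\Gamma w$ is then a proper invariant subspace, hence zero. So $\bQ w$ is invariant, contrary to $d\geq2$.

Now choose the $\gamma_i$ inductively in the image of $A$. At each step, each vector $A(n)w_j$ has to avoid finitely many proper rational subspaces. For this it suffices that finitely many non-zero polynomials do not vanish at $n$.
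\end{proof}

We next recall some facts on box seminorms, for which we refer to \cite{TZ}. We write $[R]=\{1,\ldots,R\}$ and use $\avg$ for the average over a finite set. Let $T$ be a measure preserving $\bZ^d$-action on a standard probability space $(\Omega,\mu)$, not assumed ergodic. For subgroups $H_1,\ldots,H_s\leq\bZ^d$ and a bounded real function $f$, put
$$\|f\|_{H_1,\ldots,H_s}^{2^s}=\lim_{R\to\infty}\ \avg_{h_i^0,h_i^1\in H_i\cap[-R,R]^d}\int\prod_{e\in\{0,1\}^s}T^{h_1^{e_1}+\cdots+h_s^{e_s}}f\,d\mu.$$
This seminorm is symmetric in the subgroups and does not decrease when a subgroup is added to the list. There is a $T$-invariant $\sigma$-algebra $\cZ_{H_1,\ldots,H_s}$ such that $\|f\|_{H_1,\ldots,H_s}=0$ if and only if $\bE(f|\cZ_{H_1,\ldots,H_s})=0$. The \textit{Host--Kra factors} are those with all $H_i=\bZ^d$, and $\cZ$ denotes their join.

If $H_1,\ldots,H_s$ have finite index, then
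\begin{equation}\label{eq:index}
\cZ_{H_1,\ldots,H_s}\subset\cZ.
\end{equation}
Indeed, we may assume $s\geq2$. Then $\|f\|^{2^s}_{H_1,\ldots,H_s}$ is the mean over $h,h'\in H_1$ of the non-negative quantity $\|T^hf\cdot T^{h'}f\|^{2^{s-1}}_{H_2,\ldots,H_s}$, so it is at most $[\bZ^d:H_1]^2\|f\|^{2^s}_{\bZ^d,H_2,\ldots,H_s}$. Repeating this for each subgroup gives \eqref{eq:index}.

We need the following two results.

\begin{thm}[Donoso--Ferr\'e Moragues--Koutsogiannis--Sun, Section 2.3 of \cite{DFKS}]\label{thm:pet}
Let $a_1,\ldots,a_k:\bZ^l\to\bZ^d$ be polynomial maps such that all $a_i$ and all $a_i-a_j$ with $i\neq j$ are non-constant. Then there are non-zero subgroups $H_1,\ldots,H_s\leq\bZ^d$ such that, for all bounded $f_1,\ldots,f_k$ with $\bE(f_1|\cZ_{H_1,\ldots,H_s})=0$,
$$\lim_{R\to\infty}\avg_{n\in[R]^l}\prod_{i=1}^kT^{a_i(n)}f_i=0\quad\text{in }L^2(\mu).$$
\end{thm}

\begin{thm}[Tao--Ziegler, Theorem 1.16 in \cite{TZ}]\label{thm:concat}
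A bounded function that is measurable with respect to both $\cZ_{H_1,\ldots,H_s}$ and $\cZ_{H'_1,\ldots,H'_{s'}}$ is measurable with respect to $\cZ_{(H_i+H'_j)_{i\leq s,\,j\leq s'}}$.
\end{thm}

\begin{lemma}\label{lem:commute}
The conditional expectations onto any two of the $\sigma$-algebras $\cZ_{H_1,\ldots,H_s}$ commute.
\end{lemma}

\begin{proof}
Let $\cY$ be any $T$-invariant $\sigma$-algebra, let $f$ be bounded and put $f'=\bE(f|\cY)$. In the integrals defining $\|f'\|_{H_1,\ldots,H_s}$ all factors are $\cY$-measurable, so in one of them we may replace $f'$ by $f$. The Gowers--Cauchy--Schwarz inequality then gives $\|f'\|_{H_1,\ldots,H_s}\leq\|f\|_{H_1,\ldots,H_s}$. Thus the self-adjoint operator $\bE(\cdot|\cY)$ preserves the kernel of $\bE(\cdot|\cZ_{H_1,\ldots,H_s})$, and so the two commute.
\end{proof}

Suppose now that $T$ extends to a measure preserving action of $G=\Gamma\ltimes\bZ^d$. Since $\gamma T^v\gamma^{-1}=T^{\gamma v}$, each $\gamma\in\Gamma$ maps $\cZ_{H_1,\ldots,H_s}$ to $\cZ_{\gamma H_1,\ldots,\gamma H_s}$. In particular, it preserves $\cZ$. The next proof is a variant of the Bessel inequality argument of \cite{TZ}.

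\begin{prop}\label{prop:box}
Let $f$ be bounded and $\Gamma$-invariant with $\bE(f|\cZ)=0$. Then $\bE(f|\cZ_{H_1,\ldots,H_s})=0$ for all non-zero subgroups $H_1,\ldots,H_s$.
\end{prop}

\begin{proof}
Choose non-zero $w_j\in H_j$ and take $\gamma_1,\gamma_2,\ldots$ from Lemma~\ref{lem:flee}. Let $\Pi_i$ be the conditional expectation onto $\cZ_{\gamma_iH_1,\ldots,\gamma_iH_s}$. These projections commute. Since $f$ is $\Gamma$-invariant, every $\|\Pi_if\|_2$ equals $c=\|\bE(f|\cZ_{H_1,\ldots,H_s})\|_2$.

Let $I$ be a set of $sd$ indices and put $f'=(\prod_{i\in I}\Pi_i)f$. This function lies in the range of $\Pi_i$ for each $i\in I$. By repeated use of Theorem~\ref{thm:concat}, it is measurable with respect to the factor attached to the list of all subgroups $\sum_{i\in I}\gamma_iH_{j_i}$, where $(j_i)\in[s]^I$. In each such sum some value of $j_i$ occurs at least $d$ times, so the sum has finite index. By \eqref{eq:index}, $f'$ is $\cZ$-measurable, and therefore $\|f'\|_2^2=\langle f,f'\rangle=0$.

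Now fix $k$ and write $f=\sum_{S\subset[k]}f_S$, where $f_S$ is fixed by $\Pi_i$ for $i\in S$ and killed by $\Pi_i$ for $i\in[k]\setminus S$. We have shown that $f_S=0$ when $|S|\geq sd$. Hence
$$kc^2=\sum_{i=1}^k\|\Pi_if\|_2^2=\sum_S|S|\,\|f_S\|_2^2\leq sd\,\|f\|_2^2.$$
Letting $k\to\infty$ gives $c=0$.
\end{proof}

We apply this to $\Omega=\{0,1\}^{\bZ^d}$ with the law $\mu$ of a $G$-invariant random set $E$. Let $\xi$ be the indicator of the event $0\in E$, so that $T^v\xi$ is the indicator of $v\in E$. Put
\begin{equation}\label{eq:p}
p=\bE(\xi|\cZ),\qquad p_v=T^vp.
\end{equation}

\begin{corol}\label{cor:indep}
For every finite $S\subset\bZ^d$ we have $\bP(S\subset E)=\bE\prod_{v\in S}p_v$.
\end{corol}

\begin{proof}
After a translation we may assume $0\notin S$. Both $\xi$ and $p$ are $\Gamma$-invariant. By telescoping, it suffices to show that $\int\prod_{i=1}^kT^{v_i}f_i\,d\mu=0$ when the $v_i$ are distinct and non-zero, the $f_i$ are bounded and $\Gamma$-invariant, and $f_1=\xi-p$. By invariance,
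$$\int\prod_{i=1}^kT^{v_i}f_i\,d\mu=\int\prod_{i=1}^kT^{A(n)v_i}f_i\,d\mu\quad\text{for every }n.$$
By Lemma~\ref{lem:flee}, the polynomials $A(n)v_i$ and their differences are non-constant. The averages of the right hand side therefore tend to zero, by Theorem~\ref{thm:pet} and Proposition~\ref{prop:box}.
\end{proof}

\section{Constructing invariant measures via unipotents}\label{sec:measures}

In this section $\Gamma$ is generated by finitely many unipotents, but need not be irreducible. We view $G=\Gamma\ltimes\bZ^d$ as a subgroup of $\SL_{d+1}(\bZ)$. Translations are unipotent, so $G$ also has finitely many unipotent generators. From now on $u_1,\ldots,u_m$ denote these generators, and $A_L$ is defined from them by \eqref{eq:A}. Let $\bG$ be the Zariski closure of $G$ and let $\overline G=\overline\Gamma\ltimes\bZ^d$. An integer polynomial that vanishes on $G$ vanishes on $\overline G$ modulo every $q$, so $\overline G\subset\bG(\bZ)$.

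Fix a filtered nilmanifold $Y=N/\Lambda$ and let $X=X(Y)=P/\Delta$. We use standard facts on nilpotent Lie groups from \cite[Chapter 5]{CG}. The group $P$ is the group of real points of a unipotent $\bQ$-group, whose rational points are the $g$ for which $\log g$ has rational coefficients. The group $\bG$ acts on $P$ by automorphisms, through $\gamma(g)=g\circ\gamma^{-1}$, and this action is defined over $\bQ$. The set $\log\Lambda$ lies between two lattices of rational vectors, so the same is true of $\log\Delta$. Hence $\Delta$ is a cocompact lattice in $P$.

A map into a simply connected nilpotent Lie group is called \textit{polynomial} if its logarithm is.

\begin{lemma}\label{lem:periodic}
If $r:\bZ^l\to P$ is polynomial and $\log r$ has rational coefficients, then $r(n)\Delta$ is periodic modulo some integer $q$. The same holds with $N$ and $\Lambda$ in place of $P$ and $\Delta$.
\end{lemma}

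\begin{proof}
The polynomial $\log(r(n)^{-1}r(n+n'))$ has rational coefficients and vanishes when $n'=0$. If $q$ is sufficiently divisible and $n'\in q\bZ^l$, then its value lies in a lattice contained in $\log\Delta$.
\end{proof}

\begin{thm}[Leibman \cite{L1}]\label{thm:leibman}
Let $h:\bZ^l\to H$ be a polynomial map into a connected, simply connected nilpotent Lie group with a lattice $\Lambda'$.
\begin{enumerate}
\item[(a)] The sequence $h(n)\Lambda'$ equidistributes in $H/\Lambda'$ if and only if its image equidistributes in the torus $H/[H,H]\Lambda'$.
\item[(b)] For some $q$, along each coset of $q\bZ^l$ the sequence equidistributes in a closed orbit of a closed connected subgroup of $H$.
\end{enumerate}
\end{thm}

The next proposition is our substitute for amenability.

\begin{prop}\label{prop:equi}
For every $x\in X$ the weak-$*$ limit
$$\lambda_x=\lim_{L\to\infty}\ \lim_{R\to\infty}\ \avg_{n\in[R]^{Lm}}\delta_{A_L(n)x}$$
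exists. It is algebraic and $\overline G$-invariant.
\end{prop}

\begin{proof}
Write $x=g\Delta$. We work in the algebraic $\bQ$-group $P\rtimes\bG$, in which $\gamma g\gamma^{-1}=\gamma(g)$.

\textit{Step 1: a factorization.} Let $M$ be the smallest algebraic $\bQ$-subgroup that contains $g^{-1}Gg$. It contains $g^{-1}\bG g$, so it projects onto $\bG$. The kernel $H=M\cap P$ is a unipotent $\bQ$-group, hence connected. Torsors under unipotent groups over affine varieties are trivial in characteristic zero, so $M\to\bG$ has a section $s$ that is a morphism of varieties over $\bQ$. We may assume $s(1)=1$. Write
$$s(\gamma)=r(\gamma)\gamma,\qquad g^{-1}\gamma g=h(\gamma)s(\gamma),$$
with $r(\gamma)\in P$ and $h(\gamma)\in H$. Then
\begin{equation}\label{eq:factor}
\gamma(g)=g\,h(\gamma)\,r(\gamma),\qquad h(1)=r(1)=1.
\end{equation}
Both $\log h$ and $\log r$ are polynomials in the entries of $\gamma$. The first has real coefficients and the second has rational coefficients.

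\textit{Step 2: the measure.} As $H$ is normal in $M$, the subgroup $K=gHg^{-1}$ of $P$ is $\bG$-invariant. As $H$ is rational, the orbit $Kx=gH\Delta$ is closed. Each $\gamma\in\bG(\bZ)$ maps its Haar measure to the Haar measure $\mu_\gamma$ of the closed orbit $K\gamma x$.

Since $\log r$ has rational coefficients and vanishes at $1$, there is $q$ such that $r(\gamma)\in\Delta$ whenever $\gamma\in\bG(\bZ)$ and $\gamma\equiv1$ modulo $q$. For such $\gamma$, \eqref{eq:factor} gives $\gamma x\in Kx$ and so $\mu_\gamma=\mu_1$. It follows that $\mu_\gamma$ depends only on $\gamma$ modulo $q$. Define
\begin{equation}\label{eq:lambda}
\lambda=\avg_{\gamma\in G_q}\mu_\gamma.
\end{equation}
This measure is $\overline G$-invariant, because $\overline G$ and $G$ have the same image modulo $q$, and it is algebraic. We will show that $\lambda_x=\lambda$.

\textit{Step 3: irrationality.} By a \textit{rational character} we mean a homomorphism $\eta:H\to\bR$ defined over $\bQ$. Let $W$ be the $\bQ$-vector space of rational characters with $\eta(h(\gamma))\in\bQ$ for all $\gamma\in G$. We claim that $W=0$.

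For $\gamma,\gamma'\in G$ we have
$$h(\gamma'\gamma)=h(\gamma')\cdot s(\gamma')h(\gamma)s(\gamma')^{-1}\cdot s(\gamma')s(\gamma)s(\gamma'\gamma)^{-1},$$
and the last of the three factors lies in $H(\bQ)$. Applying $\eta\in W$, we see that the rational character $y\mapsto\eta(s(\gamma')ys(\gamma')^{-1})$ also lies in $W$. Hence the $\bQ$-group $H'=\bigcap_{\eta\in W}\ker\eta$ is normalized by $Hs(G)$. This set is Zariski dense in $M$, so $H'$ is normal in $M$.

The quotient $H/H'$ is a vector group whose space of rational characters is $W$. So for $\gamma\in G$ the image of $h(\gamma)$ in $H/H'$ is rational, and the image of $g^{-1}\gamma g=h(\gamma)s(\gamma)$ in $M/H'$ is rational as well. The Zariski closure of these images is therefore a $\bQ$-subgroup of $M/H'$. By minimality of $M$, it is all of $M/H'$. On the other hand it lies in the image of $g^{-1}\bG g$, so
$$\dim M/H'\leq\dim\bG=\dim M/H.$$
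Thus $H'=H$, which proves the claim.

\textit{Step 4: equidistribution.} Let $L$ be so large that the image of $A_L$ is Zariski dense in $\bG$, and let $\eta\neq0$ be a rational character. We claim that $\eta(h(A_L(n)))$ has an irrational coefficient. Write $\eta\circ h=f_0+\sum_{i\geq1}t_if_i$, where the $f_i$ are regular functions on $\bG$ defined over $\bQ$ and $1,t_1,t_2,\ldots$ are linearly independent over $\bQ$. If the claim fails, then each $f_i$ with $i\geq1$ vanishes on the image of $A_L$, hence on $\bG$. This gives $\eta\in W$, contrary to Step 3. The constant term of $\eta(h(A_L(n)))$ is zero, so some non-constant coefficient is irrational. This remains true after any substitution $n\mapsto a+q'n$ with $a$ integral and $q'\geq 1$ an integer.

By Lemma~\ref{lem:periodic} there is $q'$ such that both $r(A_L(n))\Delta$ and $A_L(n)\bmod q$ are periodic modulo $q'$. Fix a residue class $a$ and put $r_a=r(A_L(a))$. For $n$ in this class, \eqref{eq:factor} reads
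$$A_L(n)x=g\,h(A_L(n))\,r_a\Delta.$$
The group $\Lambda'=H\cap r_a\Delta r_a^{-1}$ is a lattice in $H$ consisting of rational points. Every character of $H/[H,H]\Lambda'$ thus has the form $e^{2\pi i\eta}$ with $\eta$ a rational character. By Weyl's theorem and Theorem~\ref{thm:leibman}(a), the sequence $h(A_L(n))\Lambda'$ equidistributes in $H/\Lambda'$ along the class. So $A_L(n)x$ equidistributes along the class with respect to $\mu_{A_L(a)}$.

Let $\rho_i$ be the uniform measure on the subgroup of $G_q$ generated by $u_i$, and let $\rho=\rho_1*\cdots*\rho_m$. Summing over the residue classes gives
$$\lim_{R\to\infty}\avg_{n\in[R]^{Lm}}\delta_{A_L(n)x}=\sum_{\gamma\in G_q}\rho^{*L}(\gamma)\mu_\gamma.$$
The support of $\rho$ contains the identity and generates the finite group $G_q$. Hence $\rho^{*L}$ tends to the uniform measure, and the right hand side tends to $\lambda$.
\end{proof}

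\begin{corol}\label{cor:fixed}
Every ergodic $G$-invariant probability measure on $X$ equals $\lambda_x$ for some $x$. Moreover, if $Y_1,Y_2,\ldots$ are filtered nilmanifolds, then every non-empty compact convex $G$-invariant set $\cC$ of probability measures on $\prod_jX(Y_j)$ contains a $G$-invariant measure.
\end{corol}

\begin{proof}
Let $\nu$ be a probability measure on $X$. By dominated convergence, $\int\lambda_x\,d\nu(x)$ lies in the closed convex hull of $G\nu$. If $\nu$ is invariant, then this integral equals $\nu$. If $\nu$ is also ergodic, then extremality gives $\lambda_x=\nu$ for almost every $x$.

Let $\cC_j$ be the set of measures in $\cC$ whose projection to $X(Y_1\times\cdots\times Y_j)$ is $G$-invariant. The projection of $\cC$ is compact, convex and $G$-invariant, so $\cC_j$ is non-empty by the previous paragraph. The sets $\cC_j$ are compact and decreasing, and any measure in their intersection is $G$-invariant.
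\end{proof}

\section{Proof of the classification}

Let $\Gamma$ be irreducible again, let $E$ be a $G$-invariant random set and define $(p_v)$ by \eqref{eq:p}. We first approximate $(p_v)$ without regard to the action of $\Gamma$.

\begin{thm}[Host--Kra \cite{HK} for $d=1$, Griesmer \cite{Gr} in general, see also \cite{CS}]\label{thm:HK}
Each Host--Kra factor of an ergodic $\bZ^d$-system is an inverse limit of nilsystems, that is, of actions of $\bZ^d$ by translations on compact nilmanifolds.
\end{thm}

The nilpotent groups in this theorem may be disconnected. However, after embedding the nilmanifold in a larger one and extending the function, the values of a continuous function along an orbit take the form $F(g(v)\Lambda)$, with $N$ connected and simply connected, $g$ polynomial and $F$ continuous (see \cite[Section 2]{L2}). If $\log g$ has degree at most $D\geq 1$, we filter $N/\Lambda$ by taking $\fn_k$, for $k\geq1$, to be the $\lceil k/D\rceil$-th term of the lower central series. Then $g\in P$.

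\begin{lemma}\label{lem:approx}
For every $\epsilon>0$ there are a filtered nilmanifold $Y$, a continuous $F:Y\to[0,1]$ and a coupling of $(p_v)$ with a random $\varphi\in X(Y)$ such that
$$\bE|p_v-F(\varphi(v))|\leq\epsilon\quad\text{for all }v\in\bZ^d.$$
\end{lemma}

\begin{proof}
For almost every $\bZ^d$-ergodic component $\mu'$ of $\mu$, the function $p$ is measurable with respect to the join of the Host--Kra factors of $\mu'$. This standard fact (see also \cite{JM}) holds because $\cZ$ is generated by countably many dual functions. Each is an $L^2(\mu)$-limit of cubic averages, and passing to an almost everywhere convergent subsequence shows that it is also a dual function for almost every $\mu'$.

By Theorem~\ref{thm:HK}, $p$ is therefore an $L^1(\mu')$-limit of continuous $[0,1]$-valued functions on nilsystem factors. The pointwise ergodic theorem now shows that, almost surely, for every $\delta>0$ there are $Y$, $F$ and $\varphi\in X(Y)$ with
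\begin{equation}\label{eq:besic}
\limsup_{R\to\infty}\avg_{v\in[R]^d}|p_v-F(\varphi(v))|<\delta.
\end{equation}
Up to isomorphism there are countably many filtered nilmanifolds, and each $C(Y)$ is separable. So the pair $(Y,F)$ can always be taken from a fixed list $(Y^i,F^i)_{i\geq1}$.

We merge the first $j$ pairs into one. Filter $\bT$ with $\fn_1=0$, so that $X(\bT)$ consists of the constant sequences. Take a continuous partition of unity $\chi_1,\ldots,\chi_j$ on $\bT$ with $\chi_i(i/j)=1$, and put
$$Y^{(j)}=\bT\times Y^1\times\cdots\times Y^j,\qquad F^{(j)}(t,y)=\sum_{i=1}^j\chi_i(t)F^i(y_i).$$
Every sequence $F^i(\varphi(v))$ with $i\leq j$ and $\varphi\in X(Y^i)$ equals $F^{(j)}(\varphi'(v))$ for some $\varphi'\in X(Y^{(j)})$. The quantity
$$D_{j,R}=\min_{\varphi\in X(Y^{(j)})}\ \avg_{v\in[R]^d}|p_v-F^{(j)}(\varphi(v))|$$
is a continuous function of $(p_v)$. By \eqref{eq:besic} we have $\lim_j\limsup_RD_{j,R}=0$ almost surely. So we can fix $j$ with $\limsup_R\bE D_{j,R}\leq\epsilon$, and we take $(Y,F)=(Y^{(j)},F^{(j)})$.

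For each $R$ choose a minimizer $\varphi$ as a Borel function of $(p_v)$, and average the joint law of $((p_v),\varphi)$ over the shifts by $[R]^d$. Any weak-$*$ limit of these averages is a translation-invariant coupling with $\bE|p_0-F(\varphi(0))|\leq\epsilon$.
\end{proof}

We can now prove the remaining implication.

\begin{proof}[Proof of $(1)\implies(2)$ in Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:approx} with $\epsilon=2^{-j}$ to obtain $Y_j$, $F_j$ and $\varphi_j$. Let $\cC$ be the set of probability measures $\nu$ on $\prod_jX(Y_j)$ such that, for all $j$, all $v$ and all finite $S\subset\bZ^d$,
\begin{align}
\int|F_j(\varphi_j(v))-F_{j+1}(\varphi_{j+1}(v))|\,d\nu&\leq2^{1-j},\label{eq:cauchy}\\
\Big|\int\prod_{v\in S}F_j(\varphi_j(v))\,d\nu-\bP(S\subset E)\Big|&\leq|S|\,2^{-j}.\label{eq:moments}
\end{align}
If we draw the $\varphi_j$ conditionally independently given $(p_v)$, then their joint law lies in $\cC$, by Lemma~\ref{lem:approx} and Corollary~\ref{cor:indep}. The set $\cC$ is compact and convex because the $F_j$ are continuous. It is $G$-invariant because $\bP(\gamma S\subset E)=\bP(S\subset E)$ for all $\gamma\in G$. By Corollary~\ref{cor:fixed}, it contains a $G$-invariant measure $\nu$.

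Put $F(y)=\limsup_jF_j(y_j)$. By \eqref{eq:cauchy}, we have $F_j(\varphi_j(v))\to F(\varphi(v))$ for $\nu$-almost every $\varphi$. Then \eqref{eq:moments} gives
$$\int\prod_{v\in S}F(\varphi(v))\,d\nu=\bP(S\subset E)\quad\text{for all finite }S.$$
These probabilities determine the law of a random set. So $E$ has the law of the sample of $(F(\varphi(v)))_v$ with $\varphi$ drawn from $\nu$.

Finally, each $G$-ergodic component of $\nu$ gives a $G$-invariant sample, and the laws of these samples average to the law of $E$. As $E$ is ergodic, almost all of them equal the law of $E$. We may therefore replace $\nu$ by an ergodic component. Its projections to the spaces $X(Y_1\times\cdots\times Y_j)$ are ergodic, so they are algebraic by Corollary~\ref{cor:fixed} and Proposition~\ref{prop:equi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:congruence}]
By ergodic decomposition we may assume that the random set is ergodic. Represent it as in Theorem~\ref{thm:main}(2). The law of each $(\varphi_1,\ldots,\varphi_j)$ has the form $\lambda_x$, so it is $\overline G$-invariant by Proposition~\ref{prop:equi}. Hence the laws of $\varphi$ and of the sample are $\overline G$-invariant.
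\end{proof}

\section{Applications to Zariski dense groups}

\subsection{Describing the algebraic measures}

We use Mostow's theorem \cite{Mo}: over a field of characteristic zero, a linear algebraic group has a Levi subgroup defined over that field, and any two such subgroups are conjugate by a point of the unipotent radical over that field.

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
By Remark~\ref{rem:approx} and Corollary~\ref{cor:fixed}, the set $E$ has a $G$-invariant coupling, with error at most $\epsilon$, to the sample of $(F'(\psi(v)))_v$. Here $F'$ is continuous on a filtered nilmanifold $N/\Lambda$, and $\psi$ has law $\lambda_x$ for some $x=g\Delta$. It remains to rewrite this family in the required form. We keep the notation of the proof of Proposition~\ref{prop:equi}, where now $\bG=\ASL_d$.

Let $M_0$ be the preimage of $\SL_d$ in $M$. Its unipotent radical is $H$. A Levi $\bQ$-subgroup $S$ of $M_0$ is also a Levi subgroup of $P\rtimes\SL_d$, so $S=r^{-1}\SL_d\,r$ for some $r\in P(\bQ)$. Since $g^{-1}\SL_d\,g$ is a Levi $\bR$-subgroup of $M_0$, it equals $h^{-1}Sh$ for some $h\in H(\bR)$. Then $c=gh^{-1}r^{-1}\in P$ normalizes $\SL_d$, which means that $\gamma(c)=c$ for all $\gamma\in\SL_d(\bR)$. As $d\geq2$, the map $c$ is constant.

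The group $J=rHr^{-1}=c^{-1}Kc$ is therefore both rational and $\bG$-invariant, and
\begin{equation}\label{eq:orbit}
K\gamma x=c\,J\,\gamma(r)\Delta\quad\text{for }\gamma\in G.
\end{equation}
The spaces $V_k$ of homogeneous polynomials of degree $k$ on $\bR^d$ are absolutely irreducible and pairwise non-isomorphic representations of $\SL_d$. Hence
$$\operatorname{Lie}(J)=\bigoplus_kV_k\otimes\fn'_k,\qquad\text{where }\fn'_k=\{Z~|~v_1^kZ\in\operatorname{Lie}(J)\}$$
and $v_1$ is the first coordinate function. The subspaces $\fn'_k$ are rational and satisfy $[\fn'_i,\fn'_j]\subset\fn'_{i+j}$. They decrease, because invariance under translations gives $(v_1+1)^kZ\in\operatorname{Lie}(J)$ for $Z\in\fn'_k$.

By Lemma~\ref{lem:periodic}, we may replace $q$ by a multiple so that $r(v)\Lambda$ depends only on $v$ modulo $q$. Put
$$N'=\exp\fn'_0,\qquad\Lambda'=N'\cap\bigcap_{v\in\bZ^d}r(v)\Lambda r(v)^{-1},\qquad F(v,y\Lambda')=F'(c\,y\,r(v)\Lambda).$$
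The intersection involves finitely many commensurable lattices, so $Y=N'/\Lambda'$ is a nilmanifold, filtered by $(\fn'_k)$. Its group of polynomial maps is $J$, and $F$ is a well defined continuous function on $(\bZ/q\bZ)^d\times Y$.

For each $\gamma\in G$, the map $y\mapsto y\gamma(r)\Delta$ on $J$ descends to a $J$-equivariant map from $X(Y)$ onto $J\gamma(r)\Delta$, so it sends Haar measure to Haar measure. By \eqref{eq:lambda} and \eqref{eq:orbit}, the family $(F'(\psi(v)))_v$ has the same law as $(F(\gamma^{-1}v,\varphi(v)))_v$, with $\gamma$ uniform in $G_q$ and $\varphi$ an independent Haar random element of $X(Y)$.
\end{proof}

\subsection{Tori do not suffice}

\begin{proof}[Proof of Proposition~\ref{prop:heis}]
Let $Y=N/\Lambda$ be the Heisenberg nilmanifold. Filter it by $\fn_0=\fn_1=\operatorname{Lie}(N)$, with $\fn_2$ the centre and $\fn_3=0$. Choose a smooth function $\chi\neq0$ on $Y$, with $|\chi|\leq1$, that transforms under the central circle by the character $t\mapsto e^{2\pi it}$. Let $\varphi\in X(Y)$ be Haar random, and let $E$ be the sample of $(\frac12(1+\operatorname{Re}\chi(\varphi(v))))_v$. Haar measure on $X(Y)$ is preserved by $\ASL_d(\bZ)$, so $E$ is invariant.

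Put $b(n)=\overline{\chi(\varphi(ne_1))}$. Since $\varphi(0)$ is Haar distributed and $\int\chi=\int\chi^2=0$, we have
$$\bE[1_E(0)b(0)]=\tfrac14\|\chi\|_2^2=:c.$$
A translation-invariant coupling of $E$ and $E'$ extends, by relatively independent joinings, to a translation-invariant joint law of $(\varphi,E,E',\Theta)$. It suffices to show that the quantity
\begin{equation}\label{eq:corr}
\bE[1_{E'}(0)b(0)]=\bE\avg_{n\in[R]}1_{E'}(ne_1)b(n)
\end{equation}
is zero.

Given $\Theta$, the variables $1_{E'}(ne_1)-f(\Theta(ne_1))$ are independent, bounded and centred. For $n\leq R$, the value $b(n)$ is an $R^{O(1)}$-Lipschitz function of $\varphi\in X(Y)$. So the set of all possible vectors $(b(n))_{n\leq R}$ has a $1/R$-net, in the supremum norm, of size $R^{O(1)}$. By Hoeffding's inequality and a union bound over this net, replacing $1_{E'}(ne_1)$ by $f(\Theta(ne_1))$ changes \eqref{eq:corr} by $o(1)$ as $R\to\infty$. All the $\Theta(ne_1)$ have the same law, so we may next replace $f$ by a trigonometric polynomial, at an arbitrarily small cost that is uniform in $R$.

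It remains to show that, for almost every $\varphi$, the sequence $e^{2\pi i\theta(n)}b(n)$ has mean zero for every real polynomial $\theta$. Almost surely, the image of $\varphi(ne_1)$ in the horizontal torus $\bT^2$ is an orbit of a totally ergodic rotation. By Theorem~\ref{thm:leibman}(b), along each residue class of some modulus, the sequence $(\varphi(ne_1),\theta(n))\in Y\times\bT$ equidistributes in an orbit of a connected subgroup $H\leq N\times\bR$. This orbit projects onto $\bT^2$, so $H$ projects onto $N/[N,N]$, and hence $[H,H]=[N,N]\times\{0\}$. The Haar measure of the orbit is thus invariant under the centre of $N$. The integral of $\overline{\chi(y)}e^{2\pi it}$ against it is therefore zero, as required.
\end{proof}

\end{document}
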